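\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\D{\Delta}
\def\G{\Gamma}
\def\ep{\varepsilon}
\def\reg{{\rm reg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\hvol}{\widehat{\vol}}

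\begin{document}

\title{Minimal log discrepancies in flat families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimal log discrepancies are lower semicontinuous in every flat family of complex klt singularities, with no $\Q$-Gorenstein assumption on the total space. This settles the klt case of the semicontinuity conjecture for families, which Nakamura and Shibata showed to fail for log canonical fibers. The result extends to fibers that are not $\Q$-Gorenstein. The proof constructs a simultaneous partial resolution of the fibers in every dimension, and relies on Landi's semicontinuity theorem for a fixed variety. We also prove the analogous statement for the normalized volume, and show that a family of klt singularities along which either invariant is constant must be $\Q$-Gorenstein, provided the base has rational singularities.
\end{abstract}

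\maketitle

\tableofcontents

\section{Introduction}

The minimal log discrepancy is one of the basic measures of a singularity in birational geometry. If $X$ is a normal complex variety and $\D$ is an effective $\Q$-divisor such that $K_X+\D$ is $\Q$-Cartier, every prime divisor $E$ on a birational model $\pi:X'\to X$ has a \emph{log discrepancy}
$$
A_{X,\D}(E):=1+\ord_E\left(K_{X'}-\pi^*(K_X+\D)\right).
$$
Given an $\R$-ideal $\fa$ and a closed subset $W\subsetneq X$, the \emph{minimal log discrepancy} $\mld_W(X,\D,\fa)$ is the infimum of $A_{X,\D}(E)-\ord_E(\fa)$ over all $E$ with center in $W$.

Smaller values mean worse singularities, so one expects the invariant to be lower semicontinuous. For a point moving on a fixed variety, this was conjectured by Ambro \cite{Amb99}. It was proved in \cite{EMY03} for smooth varieties, in \cite{Nak16} for varieties with a crepant resolution by a Deligne--Mumford stack, and recently by Landi \cite{Lan26} in general.

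The \emph{semicontinuity conjecture for families} predicts the same behavior when the variety itself moves in a flat family. Nakamura and Shibata \cite{NS26} disproved it, with a family in which the minimal log discrepancy is $3$ on the special fiber and at most $8/3$ on the others. Their special fiber is log canonical but not klt, and their construction does not apply to klt varieties. Landi's method, motivic integration on Artin stacks, treats families of ideals and of closed subsets on a constant klt variety, and he expects that the variety can be allowed to vary \cite[Theorem 1.2, Remark 1.3 and Section 1.3.2]{Lan26}.

Our first theorem settles the klt case. By a \emph{family of pairs} we mean a flat morphism with normal fibers, together with a boundary that can be restricted to each fiber (Definition \ref{d:family}).

\begin{thm}\label{t:1}
Let $(X,\D)\to T$ be a family of pairs over a variety, all of whose fibers $(X_t,\D_t)$ are klt. Let $\fa$ be an $\R$-ideal on $X$ that is non-zero on every fiber, and let $W\subset X$ be a closed subset that is proper over $T$ and contains no fiber. Then
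$$
t\longmapsto\mld_{W_t}(X_t,\D_t,\fa_t)
$$
is constructible and lower semicontinuous on $T$.
\end{thm}

In particular, the conclusion of \cite[Theorem 1.2]{Lan26} holds for arbitrary families of klt varieties, without its hypotheses (3) and (4) on simultaneous stacky resolutions and without its triviality hypothesis $(\star)$.

When $K_{X/T}+\D$ is $\Q$-Cartier, Theorem \ref{t:1} can be deduced from Landi's theorem and precise inversion of adjunction, which is itself a consequence of semicontinuity by \cite{PIA26}. The point here is that flat families of klt singularities need not have this property. For instance, the cone over the rational normal quartic has a smoothing whose total space is not $\Q$-Gorenstein. On such a total space the usual discrepancies are not defined, and neither result applies.

\medskip

We therefore work throughout with a log discrepancy that makes sense on any normal variety, namely
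$$
A_{X,\D}(E):=1+\ord_E(K_{X'})+\lim_{m\to\infty}m^{-1}\ord_E\cO_X\left(m(K_X+\D)\right).
$$
This is the larger of the two discrepancies introduced in \cite{dFH09}. Following \cite{ST23}, we call $(X,\D)$ \emph{valuatively klt} if it is always positive. Sato and Takagi studied deformations of these singularities, extending the theorem of Esnault and Viehweg \cite{EV85} that klt surface singularities deform to klt singularities. The proof of Theorem \ref{t:1} gives a quantitative statement in this setting, with no $\Q$-Cartier hypothesis at all.

\begin{thm}\label{t:2}
Theorem \ref{t:1} remains true when the fibers $(X_t,\D_t)$ are only assumed to be valuatively klt.
\end{thm}

The smaller discrepancy of \cite{dFH09}, which governs multiplier ideals \cite{BdFFU15}, is not lower semicontinuous, even for toric fibers (Example \ref{e:scroll}).

The main step is Theorem \ref{t:simult}. Over a smooth base, the log canonical algebra of the total space is finitely generated, and its $\operatorname{Proj}$ is a flat $\Q$-Gorenstein family of klt pairs. Each new fiber is birational to the old one and has larger or equal log discrepancies, with equality for the general fiber. For quotient surface singularities, this is the construction that leads to the $P$-resolutions of Koll\'ar and Shepherd-Barron \cite[Section 3]{KSB88}.

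\medskip

In the last section we apply the same construction to Li's normalized volume $\hvol$ \cite{Li18}, and we examine when the semicontinuity inequalities are equalities.

\begin{thm}\label{t:3}
Let $(X,\D)\to T$ be a family of pairs with klt fibers, and let $\sigma:T\to X$ be a section.
\begin{itemize}
\item[(i)] The function $t\mapsto\hvol(\sigma(t),X_t,\D_t)$ is constructible and lower semicontinuous.
\item[(ii)] Assume that $T$ has rational singularities. If one of the two functions
$$
t\longmapsto\mld_{\sigma(t)}(X_t,\D_t),\qquad t\longmapsto\hvol(\sigma(t),X_t,\D_t)
$$
is constant, then $K_{X/T}+\D$ is $\Q$-Cartier in a neighborhood of $\sigma(T)$.
\end{itemize}
\end{thm}

Part (i) removes the $\Q$-Gorenstein hypothesis from theorems of Blum--Liu \cite{BL21} and Xu \cite{Xu20}. Part (ii) is a local counterpart of Koll\'ar's criterion that a family of stable varieties with constant canonical volume is a stable family \cite[Chapter 5]{Kol23}. The statements on minimal log discrepancies depend on the preprint \cite{Lan26}, through Theorem \ref{t:landi} only. Theorem \ref{t:simult} and the statements on volumes do not depend on it.

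\section{Log discrepancies on normal varieties}

The ground field is $\C$. Varieties are irreducible, and points are closed unless we say otherwise. A \emph{pair} $(X,\D)$ consists of a normal variety and an effective $\Q$-divisor. It is \emph{$\Q$-Gorenstein} if $K_X+\D$ is $\Q$-Cartier. The terms klt, plt and lc have their usual meaning \cite{KM98}, which includes this condition. Canonical divisors on birational models are always defined by the same rational form.

\subsection{The log discrepancy function}

Let $(X,\D)$ be a pair, and let $E$ be a prime divisor on a normal variety $X'$, proper and birational over $X$. For $m\D$ integral, we view $\cO_X(m(K_X+\D))$ as a fractional ideal. Its order along $E$ is subadditive in $m$, and is at least $-m\ord_E(D)$ if $D$ is a Cartier divisor with $D\ge K_X+\D$ near the generic point of the center of $E$. Hence
$$
A_{X,\D}(E):=1+\ord_E(K_{X'})+\inf_m m^{-1}\ord_E\cO_X\left(m(K_X+\D)\right)
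$$
is a real number, and the infimum is a limit. For a $\Q$-Gorenstein pair we recover the usual log discrepancy.

The next lemma is a form of the maximality property of nef envelopes \cite[Section 2]{BdFF12}.

\begin{lem}\label{l:env}
Let $g:Y\to X$ be a projective birational morphism, and let $(Y,\G)$ be a $\Q$-Gorenstein pair such that $K_Y+\G$ is $g$-semiample and $g_*\G\le\D$. Then
$$
A_{X,\D}\le A_{Y,\G}.
$$
Equality holds if $g$ is small and $g_*\G=\D$.
\end{lem}

\begin{proof}
For $m$ large and divisible, the fractional ideal $g_*\cO_Y(m(K_Y+\G))$ generates the invertible sheaf $\cO_Y(m(K_Y+\G))$, so the two have the same order along any $E$. The former is contained in $\cO_X(m(K_X+\D))$, and is equal to it if $g$ is small and $g_*\G=\D$.
\end{proof}

The equality case of our theorems will come from the following refinement.

\begin{lem}\label{l:strict}
In the situation of Lemma \ref{l:env}, assume that $(X,\D)$ is $\Q$-Gorenstein and that $K_Y+\G$ is $g$-ample. Then
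$$
F:=g^*(K_X+\D)-(K_Y+\G)
$$
is an effective $\Q$-Cartier divisor whose support contains every positive-dimensional fiber of $g$.
\end{lem}

\begin{proof}
We have $\ord_E(F)=A_{Y,\G}(E)-A_{X,\D}(E)\ge0$ for all $E$. A positive-dimensional fiber is connected and projective, hence a union of curves. Each of these curves has negative intersection with $F$, and so lies in its support.
\end{proof}

\subsection{Valuatively klt pairs}

\begin{defi}
A pair $(X,\D)$ is \emph{valuatively klt} if $A_{X,\D}(E)>0$ for every prime divisor $E$ over $X$.
\end{defi}

The condition is local on $X$, and it forces the coefficients of $\D$ to be less than $1$. Without boundary, these are the $\mathrm{lt}^+$ singularities of Chiecchio and Urbinati, to whom the following result is essentially due \cite{CU15}.

\begin{prop}\label{p:model}
If $(X,\D)$ is valuatively klt, there is a unique small projective birational morphism $g:Y\to X$, with $Y$ normal, such that $K_Y+\G$ is $\Q$-Cartier and $g$-ample, where $\G$ is the strict transform of $\D$. We have $A_{X,\D}=A_{Y,\G}$. In particular, $(Y,\G)$ is klt, and $A_{X,\D}$ has a positive lower bound.
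\end{prop}

We call $(Y,\G)$ the \emph{small canonical model} of $(X,\D)$.

\begin{proof}
Such a $Y$ must be the $\operatorname{Proj}$ of $\bigoplus_m\cO_X(m(K_X+\D))$, summed over the $m\ge0$ with $m\D$ integral. This gives uniqueness, and allows us to assume that $X$ is affine.

Let $X'\to X$ be a log resolution of $(X,\D)$, with exceptional prime divisors $E_i$, and let $\D'$ be the strict transform of $\D$. Pick a rational number $0<\ep<1$ with $\ep<A_{X,\D}(E_i)$ for all $i$. By \cite[Theorem 1.2]{BCHM10}, the klt pair $(X',\D'+(1-\ep)\sum E_i)$ has a log canonical model $(Y,\G)$ over $X$. If some $E_i$ were a divisor on $Y$, Lemma \ref{l:env} would give $A_{X,\D}(E_i)\le A_{Y,\G}(E_i)=\ep$. Thus $Y\to X$ is small, and $A_{X,\D}=A_{Y,\G}$ by the same lemma. These numbers are at least $1/r$ if $r(K_Y+\G)$ is Cartier.
\end{proof}

By uniqueness, $g$ is an isomorphism over the locus where $K_X+\D$ is $\Q$-Cartier.

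\section{Simultaneous modifications}

\subsection{Families of pairs}

\begin{defi}\label{d:family}
A \emph{family of pairs} $(X,\D)\to T$ consists of
\begin{itemize}
\item a flat morphism of varieties $X\to T$ whose fibers are normal varieties of dimension $n\ge1$;
\item an open set $X^\circ\subset X$, smooth over $T$, whose complement has codimension at least $2$ in every fiber;
\item a linear combination $\D$, with non-negative rational coefficients, of effective Cartier divisors on $X^\circ$ that contain no fiber of $X^\circ\to T$.
\end{itemize}
The boundary $\D_t$ on $X_t$ is the closure of $\D|_{X^\circ_t}$.
\end{defi}

Families of pairs pull back along arbitrary morphisms of varieties $T'\to T$. If $T$ is normal, then so is $X$. By taking closures, we then regard $\D$ and the relative canonical divisor $K_{X/T}$, initially defined on $X^\circ$, as Weil $\Q$-divisors on $X$. We call the family \emph{$\Q$-Gorenstein} if $K_{X/T}+\D$ is $\Q$-Cartier.

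The goal of this section is the following result.

\begin{thm}\label{t:simult}
Let $(X,\D)\to T$ be a family of pairs over a smooth variety, with valuatively klt fibers. Then $(X,\D)$ is valuatively klt, and its small canonical model $g:(Y,\G)\to X$ has the following properties.
\begin{itemize}
\item[(i)] $(Y,\G)\to T$ is a $\Q$-Gorenstein family of pairs with klt fibers.
\item[(ii)] For every $t\in T$, the morphism $g_t:Y_t\to X_t$ is birational, $K_{Y_t}+\G_t$ is $g_t$-ample, and $(g_t)_*\G_t=\D_t$. In particular,
$$
A_{X_t,\D_t}\le A_{Y_t,\G_t}.
$$
\item[(iii)] For $t$ in a dense open subset of $T$, the pair $(Y_t,\G_t)$ is the small canonical model of $(X_t,\D_t)$, and equality holds in (ii).
\end{itemize}
\end{thm}

\subsection{Restriction to a Cartier divisor}

In this subsection $(X,\D)$ is a pair, and $H\subset X$ is a normal prime Cartier divisor not contained in $\Supp\D$. Since $X$ is smooth along $H_\reg$, the restriction of $\D$ to $H_\reg$ extends to a $\Q$-divisor $\D_H$ on $H$. We assume that $(H,\D_H)$ is valuatively klt.

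We will use inversion of adjunction in the following form \cite[Theorem 4.9]{Kol13}, \cite[Proposition 5.51]{KM98}. Let $(Y,S+\Theta)$ be a $\Q$-Gorenstein pair, with $S$ a prime divisor not contained in the support of $\Theta\ge0$, and let $\Theta_S\ge0$ be the different on the normalization $S^\nu$. If $(S^\nu,\Theta_S)$ is klt, then $(Y,S+\Theta)$ is plt near $S$. In that case $S$ is normal, and it is disjoint from the components of $\Theta$ with coefficient at least $1$.

\begin{lem}\label{l:restr}
Let $g:Y\to X$ be a projective birational morphism with $Y$ normal, and let $S$ be the strict transform of $H$. Let $\Theta\ge0$ be a $\Q$-divisor on $Y$ such that $g_*\Theta=\D$ and $K_Y+S+\Theta$ is $\Q$-Cartier and $g$-semiample. Then $(Y,S+\Theta)$ is plt near $S$, and
$$
A_{H,\D_H}\le A_{S,\Theta_S}.
$$
\end{lem}

\begin{proof}
Over $X_\reg$ we can write
$$
K_Y+S+\Theta+F=g^*(K_X+H+\D),
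$$
where $F$ is $\Q$-Cartier and $g$-exceptional. Since $-F$ is $g$-nef, $F$ is effective by the negativity lemma. Let $h:S^\nu\to H$ be the induced birational morphism. Over $H_\reg\subset X_\reg$, adjunction gives
$$
K_{S^\nu}+\Theta_S+F|_{S^\nu}=h^*(K_H+\D_H).
$$
Therefore $h_*\Theta_S\le\D_H$ on $H_\reg$, and hence on $H$. As $K_{S^\nu}+\Theta_S$ is $h$-semiample, Lemma \ref{l:env} yields $A_{S^\nu,\Theta_S}\ge A_{H,\D_H}>0$. We conclude by inversion of adjunction.
\end{proof}

The next statement is an inversion of adjunction for valuatively klt pairs; compare \cite{ST23}.

\begin{prop}\label{p:deform}
The pair $(X,\D)$ is valuatively klt in a neighborhood of $H$.
\end{prop}

\begin{proof}
We may assume that $X$ is affine and that every component of $\D$ meets $H$. Since $H$ is Cartier, each component meets it in a divisor of $H$. The coefficients of $\D_H$ are less than $1$, so the same holds for $\D$. By Proposition \ref{p:model}, we can choose a rational number $0<\ep<1$ such that $A_{H,\D_H}>\ep$ on all prime divisors over $H$.

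Let $\mu:X'\to X$ be a log resolution of $(X,H+\D)$. Let $S'$ and $\D'$ be the strict transforms of $H$ and $\D$, let $E'$ be the reduced exceptional divisor, and set
$$
\Theta':=\D'+(1-\ep)E'.
$$
For a small rational $\eta>0$, the divisor $S'+\Theta'-\eta\mu^*H$ is effective with coefficients less than $1$, so it defines a klt pair on $X'$. By \cite[Theorem 1.2]{BCHM10}, this pair has a log terminal model $g:Y\to X$. Write $S$ and $\Theta$ for the push-forwards of $S'$ and $\Theta'$. Then $Y$ is $\Q$-factorial, $(Y,S+\Theta-\eta g^*H)$ is klt, and $K_Y+S+\Theta$ is $g$-nef. As $g$ is birational, the base point free theorem shows that $K_Y+S+\Theta$ is $g$-semiample. Lemma \ref{l:restr} thus applies: $(Y,S+\Theta)$ is plt near $S$, and $A_{S,\Theta_S}>\ep$.

We claim that no $g$-exceptional prime divisor $E$ meets $S$. Otherwise, since $E$ is $\Q$-Cartier, $E\cap S$ contains a prime divisor $P$ of $S$. The coefficient of $E$ in $\Theta$ is $1-\ep$. By the formula for the different of a plt pair \cite[16.6 and 16.7]{Kol92}, the coefficient of $P$ in $\Theta_S$ is at least
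$$
1-\frac1m+\frac{1-\ep}{m}\ge1-\ep
$$
for some integer $m\ge1$. This means that $A_{S,\Theta_S}(P)\le\ep$, a contradiction.

The set $g^{-1}(H)=\Supp g^*H$ is connected, and it is the union of $S$ and some exceptional divisors. By the claim, it is equal to $S$, and the images of all exceptional divisors are disjoint from $H$. After removing these images from $X$, the morphism $g$ is small and $S=g^*H$. Then $(Y,\Theta)$ is klt and $K_Y+\Theta$ is $g$-semiample, so $A_{X,\D}=A_{Y,\Theta}>0$ by Lemma \ref{l:env}.
\end{proof}

\subsection{Proof of Theorem \ref{t:simult}}

Fix $t\in T$ and let $d=\dim T$. After shrinking $T$ around $t$, choose local coordinates $z_1,\dots,z_d$ such that
$$
T_k:=\{z_{k+1}=\dots=z_d=0\}
$$
is a smooth variety of dimension $k$ for $0\le k\le d$, with $T_0=\{t\}$. Let $(X_k,\D_k)$ be the restriction of the family to $T_k$. Then $X_{k-1}$ is a normal prime Cartier divisor in $X_k$.

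By induction on the dimension of the base, $(X_k,\D_k)$ is valuatively klt for $k<d$. Proposition \ref{p:deform} shows that $(X,\D)$ is valuatively klt near $X_t$. As $t$ is arbitrary, the first assertion follows.

Let $g:(Y,\G)\to X$ be the small canonical model, and note that $g$ is an isomorphism over $X^\circ$. Let $Y_k$ be the scheme-theoretic preimage of $X_k$, with induced morphism $g_k:Y_k\to X_k$. We prove the following by descending induction on $k$:
\begin{itemize}
\item[$(*)_k$] $Y_k$ is a normal variety, $g_k$ is birational, and iterated adjunction defines a klt pair $(Y_k,\G_k)$ with $K_{Y_k}+\G_k\sim_\Q(K_Y+\G)|_{Y_k}$ and $(g_k)_*\G_k=\D_k$.
\end{itemize}
For $k=d$ this is Proposition \ref{p:model}. Assume $(*)_k$ with $k\ge1$, and write
$$
g_k^*X_{k-1}=S+R,
$$
where $S$ is the strict transform of $X_{k-1}$ and $R$ is an effective exceptional divisor with integer coefficients. The divisor $K_{Y_k}+S+(\G_k+R)$ is $g_k$-ample. By Lemma \ref{l:restr}, the corresponding pair is plt near $S$, and the pair that it induces on the normal variety $S$ is klt. In particular, $R$ is disjoint from $S$. Since $g_k^{-1}(X_{k-1})$ is connected, $R=0$.

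A generically reduced Cartier divisor on a normal variety is reduced, so $Y_{k-1}=S$ as schemes. Let $\G_{k-1}$ be the different. Its push-forward agrees with $\D_{k-1}$ on $X^\circ\cap X_{k-1}$, whose complement in $X_{k-1}$ has codimension at least $2$. This proves $(*)_{k-1}$.

It follows that $z_d,\dots,z_1$ is a regular sequence at each point of $Y_t$, so $Y\to T$ is flat there. The fibers are normal varieties, and none of them is contained in $\Supp\G$. Thus $(Y,\G)\to T$ is a family of pairs, with $Y^\circ$ the smooth locus of $Y\to T$. On that locus the differents are ordinary restrictions, so $\G_0=\G_t$. Now (i) and (ii) follow from $(*)_0$ and Lemma \ref{l:env}.

Finally, the exceptional locus of $g$ has codimension at least $2$ in $Y$, and hence in the general fiber $Y_t$. For such $t$ the morphism $g_t$ is small, which gives (iii). \qed

\begin{eg}
Let $X$ be the cone over the quartic scroll $\PP(\cO_{\PP^1}(2)^{\oplus2})\subset\PP^5$, mapped to $\mathbb A^1$ by a general linear form. The special fiber $X_0$ is the cone over the rational normal quartic. Here $Y$ is the total space of $\cO_{\PP^1}(-2)^{\oplus2}$, and $Y_0\to X_0$ is the minimal resolution. Its exceptional curve has log discrepancy $1/2$ on $X_0$ and $1$ on $Y_0$, so the inequality in (ii) can be strict.
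\end{eg}

\section{Semicontinuity of minimal log discrepancies}

\subsection{Minimal log discrepancies}\label{s:mld}

An \emph{$\R$-ideal} is a formal product $\fa=\prod_j\fa_j^{c_j}$ of finitely many non-zero ideal sheaves, with real exponents $c_j>0$. We set
$$
A_{X,\D,\fa}(E):=A_{X,\D}(E)-\sum_jc_j\ord_E(\fa_j).
$$
For a closed subset $W\subsetneq X$, let $\mld_W(X,\D,\fa)$ be the infimum of $A_{X,\D,\fa}(E)$ over all $E$ with center in $W$. As usual, a negative infimum is replaced by $-\infty$, and the value is $+\infty$ if $W$ is empty.

Let $(Y,\G)$ be $\Q$-Gorenstein, let $\fb$ be an $\R$-ideal, and let $V\subsetneq Y$ be closed. A \emph{log resolution} $\pi:Y'\to Y$ of $(Y,\G,\fb,V)$ comes with a simple normal crossing divisor $\sum E_i$ supporting the exceptional locus, the transform of $\G$, and the pull-backs of the factors of $\fb$ and of the ideal of $V$, which are required to be invertible. Put $a_i:=A_{Y,\G,\fb}(E_i)$. Since $(Y',\sum E_i)$ is lc, we have
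\begin{equation}\label{e:snc}
A_{Y,\G,\fb}(G)\ge\sum_ia_i\ord_G(E_i)
\end{equation}
for every prime divisor $G$ over $Y$. This gives the familiar alternative. If no $E_j$ with $a_j<0$ meets $\pi^{-1}(V)$, then $\mld_V(Y,\G,\fb)$ is the least $a_i$ with $\pi(E_i)\subset V$. Otherwise it is $-\infty$: either such an $E_j$ maps into $V$, or a suitable weighted blow-up of a component of some $E_i\cap E_j$ with $\pi(E_i)\subset V$ has negative log discrepancy.

\begin{lem}\label{l:generic}
Let $(Y,\G)\to T$ be a $\Q$-Gorenstein family of pairs over a smooth variety, let $\fb$ be an $\R$-ideal on $Y$, and let $V\subsetneq Y$ be closed. Then $\mld_{V_t}(Y_t,\G_t,\fb_t)$ is constant on a dense open subset of $T$. Its value there is the infimum of $A_{Y,\G,\fb}(E)$ over the prime divisors $E$ whose center lies in $V$ and dominates $T$, again replaced by $-\infty$ if negative.
\end{lem}

\begin{proof}
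Take a log resolution as above. After shrinking $T$, the variety $Y'$ and all components of all intersections of the $E_i$ are smooth and surjective over $T$, and $\pi_t$ is a log resolution of $(Y_t,\G_t,\fb_t,V_t)$ for every $t$. By adjunction, each component of $E_i\cap Y'_t$ has log discrepancy $a_i$. It remains to apply the above alternative to $Y$ and to $Y_t$.
\end{proof}

\subsection{The $\Q$-Gorenstein case}

We rely on the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{Lan26}}]\label{t:landi}
Let $Y$ be a normal variety, and let $B$ be an effective $\R$-divisor such that $K_Y+B$ is $\R$-Cartier. Then $y\mapsto\mld_y(Y,B)$ is lower semicontinuous on the closed points of $Y$.
\end{thm}

\begin{cor}\label{c:landi}
Let $(Y,\G,\fb)$ be klt, with $Y$ affine. Let $E$ be a prime divisor over $Y$ with center $Z$, and let $Z'\subset Z$ be a subvariety of codimension one. Then there is a prime divisor $F$ over $Y$ with center $Z'$ such that
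$$
A_{Y,\G,\fb}(F)\le A_{Y,\G,\fb}(E)+1.
$$
\end{cor}

\begin{proof}
Choose a log resolution $\pi$ of $(Y,\G,\fb,Z')$ such that $E$ is one of the $E_i$. Write $\fb=\prod\fb_j^{c_j}$, fix an integer $M>\max c_j$, and set
$$
B:=\G+\sum_j\sum_{k=1}^M\frac{c_j}{M}\dv(h_{jk}),
$$
where the $h_{jk}$ are general linear combinations of generators of $\fb_j$. By Bertini's theorem, $\pi$ is a log resolution of $(Y,B)$, this pair is klt, and $A_{Y,B}(E_i)=A_{Y,\G,\fb}(E_i)$ for all $i$.

Let $m(Z)$ be the least value of $A_{Y,B}$ on divisors with center exactly $Z$, and define $m(Z')$ in the same way. For a general point $z\in Z$ we have $\mld_z(Y,B)=m(Z)+\dim Z$, and similarly for $Z'$; see \cite[Section 2]{Amb99} or \cite[Remark 2.3]{Lan26}. Theorem \ref{t:landi} therefore gives
$$
m(Z')\le m(Z)+1\le A_{Y,\G,\fb}(E)+1.
$$
By \eqref{e:snc} applied to $(Y,B)$, the value $m(Z')$ is attained by a component $F$ of $\pi^{-1}(Z')$. This component is one of the $E_i$, and the result follows.
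\end{proof}

As explained in the introduction, the next proposition can be obtained by combining \cite{Lan26} and \cite{PIA26}, and we claim no novelty for it. We derive it directly from Corollary \ref{c:landi}.

\begin{prop}\label{p:qgor}
Let $(Y,\G)\to C$ be a $\Q$-Gorenstein family of pairs over a smooth curve, with klt fibers. Let $\fb$ be an $\R$-ideal that is non-zero on every fiber, and let $V\subset Y$ be a closed subset that is proper over $C$ and contains no fiber. Then, for every $0\in C$ and for general $t\in C$,
$$
\mld_{V_0}(Y_0,\G_0,\fb_0)\le\mld_{V_t}(Y_t,\G_t,\fb_t).
$$
\end{prop}

\begin{proof}
We may assume that $(Y_0,\G_0,\fb_0)$ is lc near $V_0$. By Lemma \ref{l:generic}, it suffices to prove that
\begin{equation}\label{e:goal}
\mld_{V_0}(Y_0,\G_0,\fb_0)\le a:=A_{Y,\G,\fb}(E)
\end{equation}
for every $E$ whose center $Z$ lies in $V$ and dominates $C$. For $0<\lambda<1$, the triple $(Y_0,\G_0,\fb_0^\lambda)$ is klt near $V_0$, and \eqref{e:goal} for $\fb$ follows from \eqref{e:goal} for $\fb^\lambda$ by letting $\lambda\to1$. So we may assume that $(Y_0,\G_0,\fb_0)$ is klt near $V_0$.

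Since $Z$ is proper over $C$, it meets $Y_0$. Let $Z'$ be a component of $Z\cap Y_0$; it has codimension one in $Z$. We will find a divisor over $Y_0$ with center in $Z'$ and log discrepancy at most $a$. For this purpose we may shrink $C$ around $0$, so that the point $0$ is the divisor of a regular function $z$, and replace $Y$ by an affine neighborhood of the generic point of $Z'$. By inversion of adjunction, we may then assume that
$$
A_{Y,Y_0+\G,\fb}(G)>0\quad\text{for every prime divisor }G\ne Y_0\text{ over }Y.
$$
(To apply the form recalled in Section 3.2, slightly increase the exponents of $\fb$ to rational numbers and replace $\fb$ by general divisors, as in the previous proof.)

Fix a log resolution $\pi:Y'\to Y$ of $(Y,Y_0+\G,\fb,Z')$. Let $S$ be the strict transform of $Y_0$, and let $E_1,\dots,E_r$ be the other components of the normal crossing divisor. Write
$$
a_i:=A_{Y,Y_0+\G,\fb}(E_i)>0,\qquad \pi^*Y_0=S+\sum_im_iE_i,
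$$
and choose an integer $N>a\cdot\max_i(m_i/a_i)$.

Let $\rho:\widetilde Y\to Y$ be the base change given by $s^N=z$. The variety $\widetilde Y$ is normal, $\rho$ is \'etale outside $Y_0$, and $\rho$ maps $\dv(s)$ isomorphically onto $Y_0$. With $\widetilde\G:=\rho^*\G$, we have
$$
K_{\widetilde Y}+\dv(s)+\widetilde\G=\rho^*(K_Y+Y_0+\G).
$$
If $F$ is a prime divisor over $\widetilde Y$, then $\ord_F$ restricts on $\C(Y)$ to $e\ord_G$, for some prime divisor $G$ over $Y$ and some integer $e\ge1$. The ramification formula \cite[proof of Proposition 5.20]{KM98} reads
\begin{equation}\label{e:ram}
A_{\widetilde Y,\widetilde\G,\fb}(F)=e\,A_{Y,Y_0+\G,\fb}(G)+\ord_F(s).
\end{equation}
Thus $(\widetilde Y,\widetilde\G,\fb)$ is klt. A divisor over $\widetilde Y$ lying above $E$ has log discrepancy $a$, and its center contains $\rho^{-1}(Z')$ as a subvariety of codimension one. Corollary \ref{c:landi} provides a divisor $F$ with center $\rho^{-1}(Z')$ and log discrepancy at most $a+1$.

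Let $\nu=e\ord_G$ be the restriction of $\ord_F$. It takes integer values, it has center $Z'$, and $\nu(z)=N\ord_F(s)\ge N$. By \eqref{e:snc} and \eqref{e:ram},
\begin{equation}\label{e:bound}
\sum_ia_i\nu(E_i)\le e\,A_{Y,Y_0+\G,\fb}(G)\le a.
\end{equation}
The choice of $N$ gives $\sum_im_i\nu(E_i)<N\le\nu(z)$, so $\nu(S)>0$. The center of $\nu$ on $Y'$ thus lies in $S$. It also lies in $\pi^{-1}(Z')$, and hence in some $E_i$ with $\pi(E_i)\subset Z'$. For this index we have $\nu(E_i)\ge1$, so $a_i\le a$ by \eqref{e:bound}.

Any component of the non-empty set $E_i\cap S$ is a prime divisor over $Y_0$ with center in $Z'$. By adjunction, its log discrepancy for $(Y_0,\G_0,\fb_0)$ is $a_i$. This proves \eqref{e:goal}.
\end{proof}

\subsection{The general case}

Since klt pairs are valuatively klt, it is enough to treat Theorem \ref{t:2}.

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:2}]
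Set $\phi(t):=\mld_{W_t}(X_t,\D_t,\fa_t)$. Suppose first that $T$ is smooth. Let $g:(Y,\G)\to X$ be as in Theorem \ref{t:simult}, and put $V:=g^{-1}(W)$ and $\fb:=\fa\cdot\cO_Y$. Then $V$ is proper over $T$ and contains no fiber. A divisor has center in $W_t$ on $X_t$ iff it has center in $V_t$ on $Y_t$. Hence
\begin{equation}\label{e:compare}
\phi(t)\le\mld_{V_t}(Y_t,\G_t,\fb_t)\quad\text{for all }t,\text{ with equality for general }t.
\end{equation}
By Lemma \ref{l:generic}, $\phi$ is constant on a dense open subset of $T$.

Now let $T$ be arbitrary. Applying the above to the smooth locus of a closed subvariety $T'\subset T$, we see that $\phi$ takes a constant value $\phi(T')$ on a dense open subset $U'\subset T'$. By Noetherian induction, $\phi$ takes finitely many values and has constructible level sets.

Lower semicontinuity now amounts to the inequality $\phi(t_0)\le\phi(T')$ for all $T'$ and all $t_0\in T'$. Choose a morphism $C\to T'$ from a smooth curve whose image contains $t_0$ and meets $U'$, and pull the family back to $C$. The inequality follows from \eqref{e:compare} for this family and from Proposition \ref{p:qgor}.
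\end{proof}

\begin{eg}\label{e:scroll}
The log discrepancy used for multiplier ideals in \cite{dFH09,BdFFU15} is
$$
A^-_X(E):=1+\ord_E(K_{X'})-\lim_{m\to\infty}m^{-1}\ord_E\cO_X(-mK_X).
$$
If $X$ has a small modification on which $-K$ is relatively ample, then $A^-_X$ is the usual log discrepancy of that modification. We show that Theorem \ref{t:2} fails for $A^-$.

Degenerate $\cO(2)^{\oplus2}$ to $\cO(1)\oplus\cO(3)$ on $\PP^1$, and take the cones $X_t$ over the corresponding quartic scrolls. They form a flat family of toric threefolds. Set $u_1=(1,0,0)$, $u_2=(0,1,0)$ and $u_3=(0,-1,1)$. The cone of $X_t$ is spanned by these vectors and a fourth one:
\begin{align*}
t\ne0:&\quad u_4=(-1,0,2),&u_1+u_4&=2u_2+2u_3;\\
t=0:&\quad u_4=(-1,-2,3),&u_1+u_4&=u_2+3u_3.
\end{align*}
In both cases $-K$ becomes relatively ample after subdividing along $\langle u_1,u_4\rangle$. For $t\ne0$, the result has transversal $A_1$ singularities along the exceptional curve, so the minimum of $A^-$ over the vertex is $1$. For $t=0$, its only singularity is a point of type $\frac13(1,1,2)$, and the minimum is $4/3>1$.

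On the other hand, the small canonical models are the total spaces of $\cO(-2)^{\oplus2}$ and $\cO(-1)\oplus\cO(-3)$. All fibers are thus valuatively klt, with minimal log discrepancy $2$ at the vertex.
\end{eg}

\section{A numerical criterion for $\Q$-Gorenstein families}

\subsection{The normalized volume}

Let $x$ be a point of a klt pair $(X,\D)$ of dimension $n$. The log discrepancy extends to real valuations \cite{JM12,BdFFU15}. For a real valuation $\nu$ centered at $x$, set
$$
\vol_X(\nu):=\limsup_{m\to\infty}\frac{n!}{m^n}\dim_\C\left(\cO_{X,x}/\{\nu\ge m\}\right).
$$
The \emph{normalized volume} $\hvol(x,X,\D)$ is the infimum of $A_{X,\D}(\nu)^n\vol_X(\nu)$ over all such $\nu$ with finite log discrepancy. It is positive \cite{Li18}, and the infimum is attained \cite{Blu18}. Along a section of a $\Q$-Gorenstein family of klt pairs over a smooth base, it is lower semicontinuous \cite[Theorem 1]{BL21} and constructible \cite[Theorem 1.3]{Xu20}.

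The following comparison is a variant of an observation of Liu and Xu \cite[Section 2]{LX19}.

\begin{lem}\label{l:vol}
Let $(X,\D)$ and $(Y,\G)$ be klt pairs, and let $g:Y\to X$ be a projective birational morphism such that $K_Y+\G$ is $g$-ample and $g_*\G=\D$. For $y\in Y$ and $x=g(y)$, we have
$$
\hvol(x,X,\D)\le\hvol(y,Y,\G)\quad\text{and}\quad\mld_x(X,\D)\le\mld_{g^{-1}(x)}(Y,\G).
$$
Both inequalities are strict if $\dim g^{-1}(x)>0$.
\end{lem}

\begin{proof}
Let $F$ be as in Lemma \ref{l:strict}, and let $\nu$ compute $\hvol(y,Y,\G)$. The inclusion $\cO_{X,x}\subset\cO_{Y,y}$ gives $\vol_X(\nu)\le\vol_Y(\nu)$, and we have $A_{X,\D}(\nu)=A_{Y,\G}(\nu)-\nu(F)$. This proves the first inequality. The second follows from Lemma \ref{l:env}.

If $\dim g^{-1}(x)>0$, then $g^{-1}(x)\subset\Supp F$. Hence $\nu(F)>0$, and the first inequality is strict. If $rF$ is Cartier, then $\ord_E(F)\ge1/r$ for all $E$ with center $x$, so the second is strict as well.
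\end{proof}

\subsection{Proof of Theorem \ref{t:3}}

To pass from a smooth base to a base with rational singularities we need one more result. A Weil $\Q$-divisor is \emph{numerically $\Q$-Cartier} if it is the push-forward of a relatively numerically trivial $\Q$-divisor on a projective resolution.

\begin{thm}[{\cite[Theorem 5.11]{BdFFU15}}]\label{t:num}
On a variety with rational singularities, every numerically $\Q$-Cartier divisor is $\Q$-Cartier.
\end{thm}

Write $\phi(t):=\mld_{\sigma(t)}(X_t,\D_t)$ and $\psi(t):=\hvol(\sigma(t),X_t,\D_t)$.

\smallskip\noindent\emph{Step 1: a smooth base.}
Assume that $T$ is smooth, and let $g:(Y,\G)\to X$ be as in Theorem \ref{t:simult}. For general $t$, the pair $(Y_t,\G_t)$ is the small canonical model of a $\Q$-Gorenstein pair, so $g_t$ is an isomorphism. By Zariski's main theorem, $g$ is an isomorphism over a dense open subset $U\subset T$. After shrinking $U$, the functions $\phi$ and $\psi$ take constant values $\phi(T)$ and $\psi(T)$ on $U$.

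Fix $t_0\in T$ and set $x:=\sigma(t_0)$. Choose a morphism $(C,0)\to(T,t_0)$ from a smooth curve whose image meets $U$. Since $g$ is proper, $\sigma$ lifts to a section of the $\Q$-Gorenstein family $Y\times_TC\to C$. Let $y\in Y_{t_0}$ be its value at $0$, so that $g(y)=x$. By Lemma \ref{l:vol} applied to $g_{t_0}$, and by \cite{BL21},
\begin{equation}\label{e:psi}
\psi(t_0)\le\hvol(y,Y_{t_0},\G_{t_0})\le\psi(T).
\end{equation}
Similarly, Lemma \ref{l:vol} and Theorem \ref{t:1}, applied to $(Y,\G)\to T$ and $g^{-1}(\sigma(T))$, give
\begin{equation}\label{e:phi}
\phi(t_0)\le\mld_{g^{-1}(x)}(Y_{t_0},\G_{t_0})\le\phi(T).
\end{equation}
If $\dim g^{-1}(x)>0$, the first inequalities in \eqref{e:psi} and \eqref{e:phi} are both strict. So if $\phi$ or $\psi$ is constant, then $g^{-1}(x)$ is finite. In that case $g$ is an isomorphism over a neighborhood of $x$, and $K_X+\D$ is $\Q$-Cartier there. This proves (ii) for smooth $T$.

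\smallskip\noindent\emph{Step 2: proof of (i).}
By Step 1, $\psi$ is constant on a dense open subset of every closed subvariety of $T$, and so it is constructible. As in the proof of Theorem \ref{t:2}, lower semicontinuity can then be tested after pulling back to smooth curves, where it follows from \eqref{e:psi}.

\smallskip\noindent\emph{Step 3: proof of (ii).}
The fibers have rational singularities \cite[Theorem 5.22]{KM98}, and so does $T$. By Elkik's theorem on flat morphisms \cite{Elk78}, $X$ has rational singularities.

Let $p:T'\to T$ be a projective resolution, and let $q:X'=X\times_TT'\to X$ be the projection, which is projective and birational. Put $D:=K_{X/T}+\D$, and let $D'$ be the corresponding divisor of the family $X'\to T'$. Then $D'=q^*D$ over $X^\circ$, and $q_*D'=D$. By Step 1, $D'$ is $\Q$-Cartier near $q^{-1}(\sigma(T))$. As $q$ is proper, we may replace $X$ by a neighborhood of $\sigma(T)$ and assume that $mD'$ is Cartier for some $m\ge1$, chosen so that $mD|_{X^\circ}$ is Cartier too.

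We claim that $D'$ is $q$-numerically trivial. The normalization of a curve contracted by $q$ has the form $\{x\}\times B$, where $x\in X_t$ and $B$ is a smooth projective curve mapping to $p^{-1}(t)$. Let $L$ be the pull-back of $\cO_{X'}(mD')$ to $X_t\times B$, and let $L_b$ be its restriction to $X_t\times\{b\}$ for some $b\in B$. On $X_t^\circ\times B$, the line bundle $L$ is pulled back from $X_t^\circ$, so it is isomorphic there to the pull-back of $L_b$. The complement of this open set has codimension at least $2$ in the normal variety $X_t\times B$, so the isomorphism extends. Hence $L$ has degree zero on $\{x\}\times B$, as claimed.

Pulling $D'$ back to a resolution of $X'$ shows that $D$ is numerically $\Q$-Cartier. By Theorem \ref{t:num}, it is $\Q$-Cartier. \qed

\begin{rmk}
By semicontinuity, each of $\phi$ and $\psi$ attains its maximum on an open subset of $T$, to which (ii) applies. Thus, over a base with rational singularities, both invariants are strictly smaller than their generic values at every $t$ such that the family is not $\Q$-Gorenstein at $\sigma(t)$.
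\end{rmk}

\end{document}
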